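\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newcommand\R{\mathbb{R}}
\newcommand\calH{\mathcal{H}}
\newcommand\calB{\mathcal{B}}
\newcommand\calN{\mathcal{N}}
\newcommand\calA{\mathcal{A}}
\newcommand\e{\varepsilon}
\newcommand\n{\mathbf{n}}
\newcommand\one{\mathbf{1}}
\newcommand\negl{O(L^{-\infty})}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\Div{div}
\DeclareMathOperator\sgn{sgn}
\DeclareMathOperator\med{med}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
{\LARGE Multiscale stability estimates and one-dimensional symmetry
in the Peierls--Nabarro model\\[5mm]}
\begin{minipage}[c]{0.8\textwidth}
We study the scalar Peierls--Nabarro energy, the sum of the squared
$H^{1/2}$ seminorm and a double-well potential. We prove that in
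dimension $n\le7$ a stable entire critical point is one-dimensional if
its energy grows like that of a flat interface. This establishes the
stable De Giorgi conjecture for the half-Laplacian, under the natural
energy bound, in the whole range of dimensions in which it is expected.
The proof decomposes the kernel dyadically. On most scales the solution
is described by a surface with square-integrable curvature. The few
remaining scales carry the attraction between different layers, which
we show to be incompatible with stability.
\end{minipage}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}
\subsection{The result}
We study the functional
\begin{equation}\label{energy}
E[u,\Omega]=\frac14\int_{\Omega\times\Omega}K(x-z)|u(x)-u(z)|^2\,dxdz
+\int_\Omega W(u)\,dx .
\end{equation}
Here $\Omega\subset\R^n$, and $K(z)=c_n|z|^{-n-1}$ is the kernel of
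$(-\Delta)^{1/2}$. The potential $W\in C^3(\R)$ satisfies
\begin{equation}\label{W}
\begin{gathered}
W(\pm1)=W'(\pm1)=0<W''(\pm1),\qquad W>0\text{ in }(-1,1),\\
W''<0\text{ at every zero of $W'$ in }(-1,1).
\end{gathered}
\end{equation}
The main examples are $1+\cos\pi u$ and $(1-u^2)^2$.

This is the scalar Peierls--Nabarro energy of dislocation theory, with
lengths measured in units of the core size. The kernel is critical:
all length scales contribute equally, and a flat interface has energy
of order $R^{n-1}\log R$ in $B_R$. Alberti, Bouchitt\'e and Seppecher
\cite{ABS} showed that, after division by the logarithm, such energies
$\Gamma$-converge to a line tension. Garroni and M\"uller \cite{GM}
treated anisotropic kernels and infinitely many wells. In both works
rearrangement shows that optimal profiles are one-dimensional. Conti,
Garroni and M\"uller \cite{CGM} solved the vector-valued problem without
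rearrangement, by proving that configurations of bounded energy are
almost one-dimensional on most scales.

These results describe minimizers, whereas a system that relaxes its
energy may stop at any stable equilibrium. A solution of
\begin{equation}\label{EL}
(-\Delta)^{1/2}u+W'(u)=0\quad\text{in }\R^n
\end{equation}
is called \emph{stable} if
\begin{equation}\label{stable}
\frac12\iint K(x-z)|\xi(x)-\xi(z)|^2\,dxdz+\int W''(u)\xi^2\,dx\ge0
\end{equation}
for all Lipschitz functions $\xi$ with compact support. The stable form
of De Giorgi's conjecture for the half-Laplacian asserts that stable
solutions are one-dimensional for $n\le7$. It was proved for $n=2$ by
Cabr\'e and Sol\`a-Morales \cite{CS} and for $n=3$ by Figalli and Serra
\cite{FS}. For global minimizers the conclusion was obtained by Cabr\'e
and Cinti \cite{CC} for $n=3$ and by Savin \cite{Sa} for $n\le7$.
Minimizers cannot contain two nearby interfaces of opposite
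orientation, since one can delete both. This comparison is not
available for stable solutions.

\begin{theorem}\label{main}
Let $3\le n\le7$ and let $W$ satisfy \eqref{W}. Assume that
$u:\R^n\to[-1,1]$ is a stable solution of \eqref{EL} with
\begin{equation}\label{growth}
\liminf_{R\to\infty}\frac{E[u,B_R]}{R^{n-1}\log R}<\infty .
\end{equation}
Then $u(x)=h(x\cdot e)$ for a unit vector $e$ and a monotone function $h$.
\end{theorem}

Condition \eqref{growth} is the energy bound under which the
line-tension limit is derived, and it holds for minimizers \cite{CC}.
To our knowledge the conclusion was not known for stable solutions in
any dimension $n\ge4$, with or without \eqref{growth}. We do not remove
this condition, so the unconditional conjecture is not settled here.
Lemma~\ref{apriori} shows that a stable solution can violate it at most
by a factor $(\log R)^{1/2}$.

\subsection{Connection with earlier work on interacting layers}
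For the classical Allen--Cahn equation, Tonegawa and Wickramasekera
\cite{TW} proved regularity of the limits of stable interfaces. The
interaction of layers was analyzed by Wang and Wei \cite{WW} and by
Chodosh and Mantoulidis \cite{CM}. The counterpart of
Theorem~\ref{main} in $\R^4$ is due to Florit-Simon and Serra
\cite{FSS}. For $(-\Delta)^s$ with $s<1/2$, Cabr\'e, Cinti and Serra
\cite{CCS} reduced the conjecture to the classification of stable
nonlocal minimal cones. Chan, Dipierro, Serra and Valdinoci \cite{CDSV}
obtained this classification in $\R^4$ for $s$ close to $1/2$. They
used a system with forces inversely proportional to the distance of the
layers, which goes back to D\'avila, del Pino and Wei \cite{DPW}. The
same system is behind our last step.

We borrow several other ideas. The selection of good scales comes from
\cite{CGM}. Lemma~\ref{SZ} is a nonlocal version of the inequality of
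Sternberg and Zumbrun \cite{SZ}, and its use for $BV$ bounds goes back
to \cite{CSV,FS}. An iteration on the tilt of a stable minimal
hypersurface was introduced by Bellettini \cite{Be}. The slicing
argument in Section~\ref{blowdown} is modelled on \cite{TW}.

\section{Outline of the proof}
Put $m=n-1$ and $L=\log R$. Stability bounds the oscillation of the
normal $\nabla u/|\nabla u|$ in $B_R$, summed over all dyadic scales
(Section~\ref{elementary}). On most scales $u$ is therefore close to a
jump across a smooth surface (Section~\ref{dyadic}). In
Section~\ref{local} we deduce that a solution which looks like a
\emph{single} flat layer at infinity is one-dimensional. In
Section~\ref{blowdown} we show that, on a long range of radii, $u$ looks
like a hyperplane with some multiplicity $N$.

The main point is to prove $N=1$. Formally, two layers at distance $D$
obey $L\Delta D=4/D$, and stability reads
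$4\int\zeta^2D^{-2}\le L\int|\nabla\zeta|^2$. Hence
$D\gtrsim R/\sqrt L$, and $f=\log D$ satisfies
\[
\int_{\R^m}|\zeta\nabla f-\nabla\zeta|^2\le2\int_{\R^m}|\nabla\zeta|^2 .
\]
For $m\le6$ this forces $D$ to grow like a power of $R$ smaller than
one, a contradiction. The layers see each other only on
$O(\log L)$ of the $L$ scales. For this reason the equation for $D$ can
be derived in weak form, without knowing anything about $u$ at scale
one (Section~\ref{control}). We conclude in Section~\ref{conclusion}.

\section{Elementary estimates on the nonlocal term}\label{elementary}
From now on $u:\R^n\to[-1,1]$ is a stable solution and $m\ge2$. Until
Section~\ref{blowdown}, constants depend only on $n$ and $W$. The
function $u$ is bounded in $C^{2,\alpha}$ \cite{CS}, and
$(-\Delta)^{1/2}\nabla u+W''(u)\nabla u=0$. We write $x=(x',x_n)$ and
recall that
\begin{equation}\label{norm}
\int_{\R^m}K(z',t)\,dz'=\frac1{\pi t^2},\qquad
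c_n\,\mathcal L^m(\{|z'|<1\})=\frac1\pi .
\end{equation}
Let $\mu=|\nabla u|\,dx$ and $\nu=\nabla u/|\nabla u|$, with $\nu=e_n$
where $\nabla u=0$. We define
\begin{align*}
I(x)&=\int K(x-z)|\nu(x)-\nu(z)|^2d\mu(z),\\
Q_r\beta(x)&=r^{-m-2}\int_{B_r(x)}|\beta(x)-\beta(z)|^2d\mu(z),
\qquad I_r=Q_r\nu,\\
\omega_r(x)^2&=\min_{|e|=1}r^{-m}\int_{B_{10r}(x)}|\nu-e|^2d\mu .
\end{align*}
Sums over scales always run over powers of two. Note that
$\sum_rI_r\le CI$.

Fix $c_0\in(0,1)$ such that $W''(t)\ge c_0$ for $1-c_0\le|t|\le1$, and
set $Z=\{|u|\le1-c_0\}$, $d_Z=\dist(\cdot,Z)$. For $R\ge3$ let
\[
L=\log R,\qquad\Lambda=\exp\big((\log L)^2\big).
\]
We call a quantity \emph{negligible}, and write $\negl$, if it is
$O(L^{-k})$ for every $k$. In Sections \ref{elementary}--\ref{local}
the centre of $B_R$ is arbitrary. By $\zeta_R$ we denote a standard
cutoff function between $B_R$ and $B_{2R}$. We omit the argument $x-z$
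of $K$ in double integrals.

\begin{lemma}\label{SZ}
Let $F:\R^n\to[0,\infty)$ be convex, positively one-homogeneous and
$C^1$ on $\{F>0\}$. Set $w=F(\nabla u)$ and, where $w(x)>0$,
\[
B(x,z)=w(z)-DF(\nabla u(x))\cdot\nabla u(z)\ge0 .
\]
If $\zeta$ is bounded with compact support and $w\zeta$ is Lipschitz,
then
\begin{equation}\label{SF}
\iint K\,w(x)B(x,z)\zeta(x)^2\le
\frac12\iint K\,w(x)w(z)|\zeta(x)-\zeta(z)|^2 .
\end{equation}
Moreover, with a fixed kernel $G\in L^1$, $0\le G(x)\le C|x|^{-n-1}$,
\begin{equation}\label{tail}
w\le C\,G*(w\one_Z).
\end{equation}
\end{lemma}
\begin{proof}
Let $\mathcal L_\tau$ be the operator with kernel $K\one_{|z|>\tau}$.
If $w(x)>0$, then
$w(x)-w(z)=DF(\nabla u(x))\cdot(\nabla u(x)-\nabla u(z))-B(x,z)$. Hence
\[
\mathcal L_\tau w(x)=-W''(u)w-\int_{|x-z|>\tau}KB\,dz+o(1),
\]
uniformly as $\tau\to0$. We insert this in the identity
\[
\iint_{|x-z|>\tau}\!\!K\big[|w\zeta(x)-w\zeta(z)|^2
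-w(x)w(z)|\zeta(x)-\zeta(z)|^2\big]=2\int\zeta^2w\,\mathcal L_\tau w
\]
and obtain \eqref{SF} from \eqref{stable}. Since $\mathcal L_\tau w\le0$
where $w=0$, we also have $(-\Delta)^{1/2}w+c_0w\le Cw\one_Z$ in
distributions. This gives \eqref{tail} with
$G=\int_0^\infty e^{-c_0y}P_y\,dy$, where $P_y$ is the Poisson kernel.
\end{proof}

For $F(\xi)=|\xi|$ the inequality reads
\begin{equation}\label{S}
\int\zeta^2I\,d\mu\le\iint K|\zeta(x)-\zeta(z)|^2d\mu(x)d\mu(z).
\end{equation}
To estimate the right-hand side we set
$k_R(x)=\int K(x-z)\min\{1,|x-z|/R\}^2d\mu(z)$.

\begin{lemma}\label{apriori}
For all $r>0$, $R\ge3$, $x\in\R^n$ and $|e|=1$,
\begin{gather}
\mu(B_r(x))\le Cr^m+\tfrac12\int_{B_r(x)}|\nu-e|^2d\mu,\qquad
\mu(B_r(x))\le Cr^m(1+r^2I(x)),\label{mass}\\
\mu(B_R)\le CR^mL^{1/2},\qquad
\int_{B_R}I\,d\mu\le CR^{m-2}L^{3/2},\label{ap}\\
R^2k_R(x)\le C\min\{L^{3/2},\,L+\Lambda^{-2}R^2I(x)\}.\label{kR}
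\end{gather}
\end{lemma}
\begin{proof}
We have $|\nabla u|=\partial_eu+\frac12|\nu-e|^2|\nabla u|$ and
$|\int_{B_r}\partial_eu|\le Cr^m$. This proves \eqref{mass}. Let
\[
\Theta=\sup_xR^{-m}\mu(B_R(x)),\qquad
\mathcal D=\sup_xR^{2-m}\int_{B_R(x)}I\,d\mu .
\]
Both are finite. By covering, $\mu(B_r)\le C(r/R)^nR^m\Theta$ for
$r\ge R$. Since $\nabla u$ is bounded,
\begin{equation}\label{k0}
R^2k_R(x)\le C+C\Theta+C\sum_{1\le r\le R}r^{-m}\mu(B_r(x)).
\end{equation}
We use \eqref{mass} for $r\le\delta R$. Then \eqref{S} with $\zeta_R$
gives $\mathcal D\le CL\Theta+C\delta^2\mathcal D+C_\delta\Theta^2$,
so $\mathcal D\le C\Theta(L+\Theta)$.

By \eqref{mass}, a ball $B$ of radius $r$ either has $\mu(B)\le Cr^m$,
or $I\ge cr^{-2}$ on $B$. Thus $\mu(B)\le Cr^m+Cr^2\int_BI\,d\mu$.
Summing over a cover of $B_R$ we get
$\Theta\le CR/r+C(r/R)^2\mathcal D$. The choice
$r=cR(L+\Theta)^{-1/2}$, with $c$ small, yields \eqref{ap}. Finally,
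\eqref{kR} follows from \eqref{k0} and \eqref{ap}; for the second bound
one uses \eqref{mass} on the scales $r\le R/\Lambda$.
\end{proof}

In particular,
\begin{equation}\label{Ibound}
\int_{B_R}I\,d\mu\le CLR^{-2}\mu(B_{2R})+\negl R^{m-2}.
\end{equation}

\begin{lemma}\label{core}
There is $r_1$ such that:
\begin{enumerate}
\item[(i)] $\mu(B_{r_1}(z))\ge c$ for all $z\in Z$;
\item[(ii)] $1-|u|\le C/(1+d_Z)$ and $\int_{B_R}(1-|u|)\le CR^{n-c}$;
\item[(iii)] $\mu(B_R\cap\{d_Z\ge s\})\le CR^mL^{1/2}/s$ for $s\ge1$.
\end{enumerate}
\end{lemma}
\begin{proof}
If (i) failed, a sequence of stable solutions would converge to a
constant stable solution with value in $(-1,1)$. This contradicts
\eqref{W}. For (ii) let $d=d_Z(x)>0$ and, say, $u(x)>0$. Then
$((-\Delta)^{1/2}+c_0)(1-u)\le C\one_{\R^n\setminus B_d(x)}$, and we
convolve with $G$. By (i) the set $B_R\cap\{d_Z\le s\}$ has volume at
most $Cs^n\mu(B_{3R})$ for $r_1\le s\le R$. Taking $s=R^{1/(n+1)}$
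gives the integral bound. Assertion (iii) follows from \eqref{tail}
and \eqref{ap}.
\end{proof}

\begin{lemma}\label{step}
Let $r\ge3$, $|e|=1$, and
$\omega^2=r^{-m}\int_{B_{10r}(x)}|\nu-e|^2d\mu\le1$. Then there is
$b\in\R$ such that $h(z)=\sgn(e\cdot(z-x)-b)$ satisfies
\[
r^{-n}\int_{B_{7r}(x)}|u-h|\le C(\omega+r^{-c}),\qquad
\Big|\int\phi\,d\mu-\int\phi\,d|Dh|\Big|\le C(\omega+r^{-c})r^m
\]
for all $\phi$ supported in $B_{7r}(x)$ with $|\nabla\phi|\le1/r$.
\end{lemma}
\begin{proof}
By \eqref{mass}, $\int_{B_{10r}(x)}|\nu-e|\,d\mu\le C\omega r^m$. We
work in the cylinder of radius and half-height $7r$ with axis $e$. By
Poincar\'e's inequality $u$ differs in mean by at most $C\omega$ from
its cross-sectional average. This average has negative variation at
most $C\omega$. So $u$ is equally close to a nondecreasing function of
$e\cdot z$, and Lemma~\ref{core}(ii) gives the first estimate. For the
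second, replace $d\mu$ by $\partial_eu\,dz$ and integrate by parts.
\end{proof}

\begin{lemma}\label{persist}
There is $c_1>0$ such that $\mu(B_r(x))\ge c_1r^m$ whenever $x\in Z$,
$r\ge4r_1$ and $I(x)\le c_1r^{-2}$. Consequently, for $8r_1\le r\le R$,
\[
\mu\big(\{x\in B_R:\mu(B_r(x))<2^{-m}c_1r^m\}\big)
\le CR^mL^{3/2}\big((r/R)^2+1/r\big).
\]
\end{lemma}
\begin{proof}
Let $x=0$ and $\nu(0)=e_n$. Take a smooth function
$\eta:[0,\infty)\to[0,1]$ which is nonincreasing, equals $1$ on
$[0,1/4]$, and vanishes beyond $1/2$. Put
\[
\vartheta(s)=s^{-m}\int\eta(|z'|/s)\,\eta(|z_n|/s)\,\partial_nu\,dz .
\]
The $s$-derivative of $s^{-m}\eta(|z'|/s)$ is a divergence in $z'$. Two
integrations by parts turn its contribution into a term containing
$\nabla'u$. The $s$-derivative of $\eta(|z_n|/s)$ is nonnegative.
Hence, for $s\le r$,
\[
s\vartheta'(s)\ge-Cs^{-m}\int_{B_s}|\nu-e_n|\,d\mu\ge-Cs\,I(0)^{1/2}.
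\]
By Lemma~\ref{core}(i), $\vartheta(4r_1)\ge c-C\sqrt{c_1}$. Thus
$\vartheta(r)\ge c_1$ if $c_1$ is small.

For the second assertion let $Z_b=Z\cap\{I>4c_1r^{-2}\}$. The points in
question have distance at least $r/2$ from $Z\setminus Z_b$. By
\eqref{ap}, $Z_b$ has $\mu$-measure at most $Cr^2R^{m-2}L^{3/2}$ in
every ball of radius $R$. We conclude with \eqref{tail}.
\end{proof}

\section{Dyadic decomposition and approximation by surfaces}\label{dyadic}
Let $\varphi$ be the standard radial mollifier and
$\varphi_r=r^{-n}\varphi(\cdot/r)$. For $R$ large and
$\Lambda\le r\le R/\Lambda$ we put $\e=\e(r)=(1/r+r/R)^{1/10}$. This
number is negligible, so powers of $L$ can be absorbed in $\e^c$ by
decreasing $c>0$. We define
\begin{gather*}
v=\varphi_r*u,\qquad\Sigma=\{v=0,\ \omega_r<\e\},\qquad
\calB=\{v=0,\ \omega_r\ge\e\},\\
\kappa=\min\{1,(\dist(\cdot,\calB)/r-20)_+\}.
\end{gather*}
We call $\Sigma$ the \emph{surface at scale $r$}. Its normal is
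$\n=\nabla v/|\nabla v|$ and its second fundamental form is $A$.
Integrals over $\Sigma$ are taken with respect to $\calH^m$.

\begin{proposition}\label{surface}
\begin{enumerate}
\item[(i)] If $x\in\Sigma$, the estimates of Lemma~\ref{step} hold with
$e=\n(x)$, $b=0$ and error $\e^c$, and
$\int_{B_{10r}(x)}|\nu-\n(x)|^2d\mu\le C\e^2r^m$. The set
$\{v=0\}\cap B_{6r}(x)$ is a smooth graph with slope at most $\e^c$ over
the tangent plane, and
\[
|A(x)|^2\le Cr^{-2}\omega_r(x)^2\le CI_{11r}(z)
\quad\text{for all }z\in B_r(x).
\]
\item[(ii)] $\calB\cap B_R$ can be covered by $\e^c(R/r)^{m-1}$ balls of
radius $r$.
\item[(iii)] The points of $B_R$ at distance more than $r$ from
$\Sigma\cap\{\kappa=1\}$ have $\mu$-measure at most $\e^cR^m$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Apply Lemma~\ref{step} with the optimal $e$. Since $v(x)=0$, we have
$|b|\le\e^cr$. Hence, after scaling, $v$ is $C^2$-close to
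$\varphi_r*h$ in $B_{6r}(x)$, and $|\nabla v(x)|\ge c/r$. For unit
vectors $\tau\perp e$ we have
$|\partial_\tau v(x)|+r|\nabla\partial_\tau v(x)|\le C\omega_r(x)/r$.
All claims follow.

(ii) If $v(x)=0$, then Lemma~\ref{core}(ii) and Poincar\'e's inequality
give $\mu(B_r(x))\ge cr^m$. If $x\in\calB$, then also
$I\ge c\e^2r^{-2}$ on $B_r(x)$. By \eqref{ap} there are at most
$C\e^{-2}(R/r)^{m-2}L^{3/2}$ disjoint balls of this kind, and
$r/R\le\e^{10}$.

(iii) By (ii), \eqref{ap} and Lemma~\ref{persist} we may discard the
points within distance $30r$ of $\calB$, those with $I\ge\e^2r^{-2}$,
and those with $\mu(B_{r/2}(x))<cr^m$. At any other point $x$,
Lemma~\ref{step} applies with $e=\nu(x)$, and $|b|\le0.6\,r$. So $v$ has
a zero in $B_r(x)$, and $\kappa=1$ there.
\end{proof}

By (ii),
\begin{equation}\label{kappa}
\calH^m(\Sigma\cap B_R\cap\{\kappa<1\})
+R\int_{\Sigma\cap B_R}|\nabla\kappa|\le\e^cR^m .
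\end{equation}
Let $\Xi(x,\nu)$ be supported in $B_R$, with $|\Xi|\le1$ and with
$r|\nabla_x\Xi|+|\nabla_\nu\Xi|$ bounded by a fixed power of $L$. Using
(i), (iii) and a partition of unity at scale $r$ we obtain
\begin{equation}\label{ident}
\int\Xi(x,\nu)\,d\mu=2\int_\Sigma\kappa\,\Xi(x,\n)+O(\e^cR^m).
\end{equation}

We now decompose the kernel as $K=\sum_sK_s$, where
$K_s(z)=K(z)\eta(|z|/s)$ with a fixed smooth $\eta\ge0$ supported in
$[1/4,1]$. Then $\int\eta(t)\,dt/t=\log2$, and by \eqref{norm}, for
$|e|=1$ and unit vectors $\tau\perp e$,
\begin{equation}\label{flatvalues}
\int_{\R^n}K_s(z)|z\cdot e|\,dz
=2\int_{e^\perp}K_s(z)|z\cdot\tau|^2d\calH^m=\frac{2\log2}\pi .
\end{equation}
Let $X\in C_c^\infty(B_R;\R^n)$ and $\Phi_t=\mathrm{id}+tX$. Denote by
$E_s(t)$ the change of $\frac14\iint K_s|u(x)-u(z)|^2$ when $u$ is
replaced by $u\circ\Phi_t^{-1}$. By \eqref{EL} and \eqref{stable},
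\begin{equation}\label{inner}
\sum_sE_s'(0)+\int W(u)\Div X=0,\qquad
\sum_sE_s''(0)\ge-C\int W(u)|\nabla X|^2 .
\end{equation}
For $i=1,2$, a change of variables gives
$E_s^{(i)}(0)=\frac14\iint\Gamma(x,z)|u(x)-u(z)|^2$, where
\[
\Gamma=\partial_t^i\big|_{t=0}\big[K_s(\Phi_tx-\Phi_tz)
\det D\Phi_t(x)\det D\Phi_t(z)\big].
\]
We have $|\Gamma|\le Cs^{-n-1}\sup_{[x,z]}|\nabla X|^i$. Bounding
$|u(x)-u(z)|$ by the integral of $|\nabla u|$ along $[x,z]$, or by $2$,
we get
\begin{equation}\label{crude}
|E_s^{(i)}(0)|\le C\min\{1,s\}\int\sup_{B_s(x)}|\nabla X|^i\,d\mu(x),
\qquad|E_s^{(i)}(0)|\le\frac{CR^n}s\|\nabla X\|_\infty^i .
\end{equation}
On most scales these terms can be computed. We write
$\mathrm{Jac}_\nu\Phi=\det D\Phi\,|D\Phi^{-T}\nu|$ for the Jacobian on
$\nu^\perp$, so that $\partial_t\mathrm{Jac}_\nu\Phi_t|_{t=0}=\Div_\nu X$
is the tangential divergence.

\begin{proposition}\label{onescale}
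Let $\Lambda\le s\le R/\Lambda$ and $\e=\e(s)$. Then
\begin{equation}\label{lower}
\iint_{B_R\times B_R}K_s|u(x)-u(z)|^2\ge c\mu(B_{R/2})-\e^cR^m .
\end{equation}
If $\zeta=\zeta_0(\cdot/R)$ with a fixed $\zeta_0\in C_c^\infty$, then
\begin{equation}\label{dir}
\iint K_s|\zeta(x)-\zeta(z)|^2d\mu\,d\mu\le
\frac{2\log2}\pi\int|\nabla\zeta|^2d\mu+C_{\zeta_0}\e^cR^{m-2}.
\end{equation}
Finally, for $i=1,2$,
\begin{multline}\label{var}
\Big|E_s^{(i)}(0)-\frac{\log2}\pi\int\partial_t^i
\mathrm{Jac}_\nu\Phi_t\big|_{t=0}\,d\mu\Big|\\
\le CR^m\|\nabla X\|_\infty^{i-1}
\big(\e^c\|\nabla X\|_\infty+L^{1/2}s\|\nabla^2X\|_\infty\big).
\end{multline}
\end{proposition}
\begin{proof}
We use the surface at scale $s$. By Proposition~\ref{surface}(iii) and
\eqref{ap}, the points $x$ at distance more than $3s$ from
$\Sigma\cap\{\kappa=1\}$ contribute only to the error terms. Near this
set, Proposition~\ref{surface}(i) lets us replace $u$ by a flat jump
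$h$, and $\mu$ by $|Dh|$, with relative error $\e^c$. We also replace
$\zeta$ and $X$ by their affine approximations. For a flat jump with
normal $e$, the integral of $|h(x)-h(x+z)|^2$ in $x$ is $4|z\cdot e|$ per
unit area. Thus \eqref{lower} and \eqref{dir} follow from
\eqref{flatvalues} and \eqref{ident}. So does \eqref{var}, because for a
linear map $\Phi$
\[
(\det\Phi)^2\int K_s(\Phi z)|z\cdot e|\,dz
=\frac{2\log2}\pi\,\mathrm{Jac}_e\Phi .\qedhere
\]
\end{proof}

\section{Solutions which are close to a single layer}\label{local}
For $a\in[1/2,2]$ let
\[
M_a(x,r)=r^{-m}\mu(B_r(x)\cap\{\nu_n<a\}).
\]
For $a>1$ this is the full mass ratio. We apply Lemma~\ref{SZ} with
$F_a(\xi)=(a|\xi|-\xi_n)_+$. In this case
$B(x,z)\ge\frac a2|\nabla u(z)||\nu(x)-\nu(z)|^2$. So
$w=F_a(\nabla u)$ satisfies
\begin{equation}\label{cacc}
\int_{B_{3R/4}}wI\,dx\le C\int_{B_R}w\,k_R\,dx .
\end{equation}

\begin{lemma}\label{onestep}
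Let $k\ge1$, $0<\delta\le1/4$, $a\in[3/4,2]$. For $R\ge R(k)$,
\[
M_{a-\delta}(x,R/2)\le C\delta^{-3}\big(M_a(x,R)+L^{-k}\big)^{m/(m-1)}.
\]
\end{lemma}
\begin{proof}
By \eqref{ap} we may assume $\delta\ge L^{-k}$. Let
$\bar M=M_a(x,R)+L^{-k}$ and $Y=B_{3R/4}\cap\{\nu_n<a-\delta/4\}$. By
\eqref{cacc} and \eqref{kR},
$\int_YI\,d\mu\le C\delta^{-1}LR^{m-2}\bar M$. There are at least $cL$
dyadic scales $r\in[R^{1/4},R^{1/2}]$. For one of them
\[
\int_YI_{11r}\,d\mu\le C\delta^{-1}R^{m-2}\bar M .
\]
Let $\Sigma$ be the surface at this scale and
$S=\Sigma\cap B_{2R/3}\cap\{\n_n<a-\delta/2\}$. Each $y\in S$ has
$\mu(Y\cap B_r(y))\ge cr^m$. Hence Proposition~\ref{surface}(i) and
Fubini's theorem give
\[
\calH^m(S)\le CR^m\bar M,\qquad
\int_S|A|^2\le C\delta^{-1}R^{m-2}\bar M .
\]
The Michael--Simon inequality \cite{MS} states that
$\|g\|_{L^{m/(m-1)}(\Sigma)}\le C\int_\Sigma(|\nabla g|+|H||g|)$ for
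Lipschitz $g$ with compact support, $H$ being the mean curvature. We
take $g=\kappa\zeta\,\Xi(\n_n)$. Here $\zeta$ cuts off between
$B_{3R/5}$ and $B_{2R/3}$, and $\Xi$ decreases from $1$ to $0$ on
$[a-3\delta/4,a-\delta/2]$. By \eqref{kappa} the right-hand side is at
most $C\delta^{-3/2}R^{m-1}\bar M$. By \eqref{ident} and \eqref{kappa},
$\int_\Sigma g^{m/(m-1)}\ge R^m(cM_{a-\delta}(x,R/2)-\negl)$.
\end{proof}

\begin{lemma}\label{iterate}
For $0<\delta\le1/8$ there are $\epsilon_\delta>0$ and $r_\delta$ with
the following property. If $a\in[7/8,2]$ and
$M_a(x_0,R)\le\epsilon_\delta$, then
\[
M_{a-\delta}(x,r)\le\min\{\delta,\,C(r/R+1/\log r)\}
\quad\text{for }x\in B_{R/2}(x_0),\ r_\delta\le r\le R/2 .
\]
\end{lemma}
\begin{proof}
Let $\rho_i=2^{-i-1}R$, $k=12m$,
$b_i=2^{m-i}\epsilon_\delta+(\log\rho_i)^{-k}$,
$\delta_i=b_i^{1/(6m)}$, and $a_i=a-\sum_{l<i}\delta_l$. We consider
only indices with $\rho_i\ge r_\delta$. If $\epsilon_\delta$ is small
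and $r_\delta$ is large, then $\sum\delta_i\le\delta$ and all $b_i$ are
small. We have $M_{a_0}(x,\rho_0)\le b_0$. If
$M_{a_i}(x,\rho_i)\le b_i$, Lemma~\ref{onestep} gives
$M_{a_{i+1}}(x,\rho_{i+1})\le Cb_i^{1+1/(2m)}\le b_i/2\le b_{i+1}$.
\end{proof}

\begin{proposition}\label{liouville}
Let $a\in[3/4,2]$. If $\sup_xM_a(x,r)\to0$ as $r\to\infty$, then
$\nu_n\ge a$ holds $\mu$-almost everywhere.
\end{proposition}
\begin{proof}
Let $1/2\le a'<a$ and $w=F_{a'}(\nabla u)$. Fix $r\ge4r_1$ with
$\sup_xM_a(x,r)\le c_1/2$, and let $x\in Z$ with $w(x)>0$. By
Lemma~\ref{persist}, either $I(x)\ge c_1r^{-2}$, or
$\mu(B_r(x)\cap\{\nu_n\ge a\})\ge c_1r^m/2$. In both cases $I(x)\ge c'$,
with $c'>0$ independent of $x$. From \eqref{tail}, \eqref{cacc} and
\eqref{kR} we obtain, for large $R$,
\[
\sup_x\int_{B_R(x)}w\le C\sup_x\int_{B_R(x)\cap Z}w
\le\frac{CL^{3/2}}{c'R^2}\sup_x\int_{B_R(x)}w .
\]
Hence $w=0$.
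\end{proof}

\begin{lemma}\label{density}
For all $z\in Z$ and $r\ge r_1$ one has $\mu(B_r(z))\ge cr^m$. For every
ball of radius $r\ge r_1$, $\int_{B_r}W(u)\le C\mu(B_{3r})+Cr^{n-2}$.
\end{lemma}
\begin{proof}
Otherwise there are stable solutions $u_j$ with $0\in Z(u_j)$ and radii
$R_j$ with $M_2(0,R_j)\to0$. By Lemma~\ref{core}(i), $R_j\to\infty$. By
Lemma~\ref{iterate} a limit of the $u_j$ satisfies
$\sup_xM_{3/2}(x,r)\to0$. By Proposition~\ref{liouville} it is constant,
which contradicts Lemma~\ref{core}(i). Consequently
$B_r\cap\{d_Z\le s\}$ has volume at most $Cs\,\mu(B_{3r})$ for
$r_1\le s\le r$. The second claim follows since $W(u)\le C(1+d_Z)^{-2}$.
\end{proof}

We shall often use the following consequence. If the error in
Lemma~\ref{step} is small, then $Z\cap B_{6r}(x)$ lies in a thin slab
around the jump set of $h$. Indeed, a point of $Z$ outside the slab
would carry too much mass.

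\begin{lemma}\label{flat}
There are $\epsilon_0>0$ and $r_2$ with the following property. Call
$B_r(x)$ \emph{flat}, with normal $e$, if $r\ge100r_2$,
$d_Z(x)\le r/100$, and $\int_{B_{100r}(x)}|\nu-e|^2d\mu\le\epsilon_0r^m$.
In a flat ball,
\begin{equation}\label{cone}
|(z-z')\cdot e|\le|z-z'|/100+r_2\quad\text{for }z,z'\in Z\cap B_{3r}(x).
\end{equation}
Moreover, if $|\beta|\le1$ and $100r_2\le s\le r$, then
\begin{equation}\label{poinc}
\min_b\int_{B_r(x)}|\beta-b|^2d\mu\le
Cr^2\int_{B_{4r}(x)}Q_s\beta\,d\mu+Cr^m(\log r)^{1/2}/s .
\end{equation}
\end{lemma}
\begin{proof}
Let $e=e_n$. We apply Lemma~\ref{iterate} with $a=1-\delta$ and $\delta$
small. Together with \eqref{mass} it gives
$\int_{B_t(z)}|\nu-e|^2d\mu\le C\delta t^m$ and $\mu(B_t(z))\le Ct^m$
for all $z\in B_{50r}(x)$ and $r_\delta\le t\le50r$. The slab property
at all these scales implies \eqref{cone}. Since $u$ has opposite signs
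above and below the slab at scale $r$, every vertical line which meets
$B_{2r}(x)$ meets $Z\cap B_{3r}(x)$.

Take a lattice of spacing $s/(100m)$ in the disc
$\{|z'-x'|<3r/2\}$, and a point $z_k\in Z\cap B_{3r}(x)$ above each
lattice point. By \eqref{cone} the balls $B_{s/4}(z_k)$ have bounded
overlap and cover $B_r(x)\cap\{d_Z\le s/8\}$. The union of two
neighbouring balls has diameter less than $s$. Each ball has mass
comparable to $s^m$. The discrete Poincar\'e inequality for the means of
$\beta$ on these balls gives \eqref{poinc} on their union. The rest of
$B_r(x)$ is estimated by Lemma~\ref{core}(iii).
\end{proof}

\section{Convergence to a hyperplane with multiplicity}\label{blowdown}
From now on $n\le7$ and \eqref{growth} holds, and constants may depend
on $u$. If $Z=\emptyset$, then $u$ is constant by Lemma~\ref{core}(ii).
So we assume $0\in Z$, and $B_R$ is centred at the origin. Let $V_R$ be
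the varifold
\[
V_R(\Xi)=\tfrac12R^{-m}\int\Xi(x/R,\nu^\perp)\,d\mu .
\]

We use two theorems on varifolds. By Allard's compactness theorem
\cite{Al}, a limit of integral varifolds with locally bounded masses
and first variations is integral. Wickramasekera's theorem
\cite[Theorem~18.1 and Section~3]{Wi} concerns a stationary integral
$m$-varifold in a ball of $\R^{m+1}$, $2\le m\le6$. Assume that its
regular part is stable, and that no tangent cone is supported on three
or more distinct half-hyperplanes with a common boundary. Then its
support is a smooth embedded hypersurface.

\begin{proposition}\label{plane}
After a rotation, there are radii $R_j\to\infty$ and an integer
$N\ge1$ with the following property. Let $L=\log R_j$. For every choice
of $R\in[L^{-200}R_j,L^{200}R_j]$, the varifolds $V_R$ converge to the
hyperplane $\{x_n=0\}$ with multiplicity $N$.
\end{proposition}
\begin{proof}
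{\bf Step 1. Variations.}
We use \eqref{inner} with $X=RX_0(\cdot/R)$, and evaluate the scales in
$[\Lambda,R/\Lambda]$ by \eqref{var}. By \eqref{crude}, \eqref{ap} and
Lemma~\ref{density}, the other scales and the potential contribute
$O(R^mL^{1/2}\log\Lambda)$. After division by $LR^m$, the first and
second variations of area satisfy
\begin{equation}\label{almost}
|\delta V_R(X_0)|\le C_{X_0}L^{-1/3},\qquad
\delta^2V_R(X_0)\ge-C_{X_0}L^{-1/3}.
\end{equation}

{\bf Step 2. Choice of the radii.}
Summing \eqref{lower} over the scales and using \eqref{growth}, we find
$\bar R_j\to\infty$ with $\mu(B_{\bar R_j})\le C\bar R_j^m$. For
$\phi\in C_c^\infty$ and $R=e^t$ set $\Theta_\phi(t)=\int\phi\,dV_R$. By
\eqref{almost} with $X_0=\phi(x)x$,
\begin{equation}\label{mono}
\Theta_\phi'(t)=-\int(x\cdot\nu)(\nu\cdot\nabla\phi)\,dV_R+O(L^{-1/3}).
\end{equation}
Let $\mathfrak d(t)=\int_{B_{1/2}}(x\cdot\nu)^2dV_R$. For $\phi=\varphi$
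we get $\Theta_\varphi'\ge c\,\mathfrak d-CL^{-1/3}$. Consider the
interval of length $L^{1/3}$ which ends at $\log\bar R_j$. On it
$\Theta_\varphi\le C$ and $\int\mathfrak d\,dt\le C$. So it contains an
interval of length $402\log L$ on which
$\int\mathfrak d\,dt\le CL^{-1/3}\log L$. Let $\log R_j$ be the midpoint
of the latter.

By \eqref{mono} and H\"older's inequality, the oscillation of each
$\Theta_\phi$ over the range in the statement is
$O(L^{-1/6}\log L)$. Hence, along a subsequence, the weights of $V_R$
converge to one dilation-invariant measure for all choices of $R$. It
is not zero, by Lemma~\ref{density}. Let $V$ be a limit of $V_R$. By
\eqref{almost}, $V$ is stationary and $\delta^2V\ge0$.

{\bf Step 3. Integrality.}
By \eqref{Ibound}, on any given ball $B_{CR}$ there is a scale
$r\in[R^{1/4},R^{1/2}]$ with $\int I_{11r}\,d\mu\le CR^{m-2}$. We
rescale the corresponding surface by $1/R$. It satisfies
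\begin{equation}\label{L2}
\int_\Sigma(1+|A|^2)\le C,\qquad\int_\Sigma|\nabla\kappa|\to0,
\end{equation}
and it converges to $V$ by \eqref{ident}. We cut it along a level set of
$\kappa$ with small $\calH^{m-1}$-measure. Then Allard's theorem shows
that $V$ is integral. In particular $V$ is determined by its weight,
so it is a cone and does not depend on the choice of $R$. Its regular
part is stable, since $\delta^2V\ge0$.

{\bf Step 4. Tangent cones.}
Suppose that $V$ has a tangent cone supported on $Y\times\R^{m-1}$,
where $Y\subset\R^2$ is a union of at least three rays. Write points as
$(w,y)\in\R^2\times\R^{m-1}$. By a diagonal argument and Step~3, this
cone is the limit in $\{|w|<2,|y|<2\}$ of rescaled surfaces $\Sigma_j$
which obey \eqref{L2}. By Proposition~\ref{surface}(ii), the projection
of $\{\kappa<1\}$ onto the $y$-space has measure $o(1)$. Let $\gamma_y$
be the slice $\Sigma_j\cap(\{|w|<1\}\times\{y\})$, oriented by $\n$.

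Fix a ray of $Y$, with direction $\tau$ and normal $e$. Let $\phi\ge0$
be a bump function near $\tau/2$ whose support meets no other ray. Let
$\Xi$ be odd and smooth, with $\Xi=0$ on $[-1/2,1/2]$ and $\Xi(1)=1$.
Consider
\[
n_j(y)=\int_{\gamma_y}\kappa\,\phi(w)\,\Xi(\n\cdot e)\,\tau\cdot dw .
\]
By Stokes' theorem and \eqref{L2}, $n_j$ is bounded in $BV$. By varifold
convergence it tends weakly, hence in $L^1$, to a nonzero constant.

Choose two rays of $Y$ which are not collinear. By the coarea formula
we find regular values $y_j$ such that $n_j(y_j)\ne0$ for both rays,
$\kappa=1$ on $\{|w|\le1\}\times\{y_j\}$, and
\[
\int_{\gamma_{y_j}}(1+|A|^2)\le C,\qquad
\int_{\gamma_{y_j}}\big(|\n^y|^2+\dist(w,Y)\big)\to0 .
\]
Here $\n^y$ is the $y$-component of $\n$. The slice consists of disjoint
curves without endpoints in the open disc. Along them $\n$ is uniformly
H\"older continuous.

For each of the two rays, one curve contains a point of
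$\operatorname{supp}\phi$ where $|\n\cdot e|\ge1/2$. Near this point its
curvature is at most $C|A|$, so its length is bounded from below.
Therefore $\n^y\to0$ uniformly on the whole curve, and its curvature is
bounded in $L^2$. A subsequence converges in $C^1$ to a unit-speed curve
contained in $Y$. This can only be the diameter containing the ray. The
two diameters cross transversally, which contradicts embeddedness.

By Wickramasekera's theorem the cone $V$ is smooth at its vertex. So it
is a hyperplane with integer multiplicity.
\end{proof}

\section{Control of the curvature with the interaction energy}\label{control}
We keep $R_j$, $N$, $L=\log R_j$ and the corresponding $\Lambda$. Unless
otherwise stated, $R$ lies in $[L^{-2}R_j,L^{102}R_j]$, and $o(\cdot)$ is
uniform in $R$ as $j\to\infty$. We have $\mu(B_R)\le CR^m$. If
$I(x)=0$ for some $x$, then $\nu$ is constant and Theorem~\ref{main}
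holds. So we assume $I>0$.

From now on $\Sigma$ is the surface at scale $\sigma=R_j/\Lambda$,
constructed for the ball of radius $L^{200}R_j$. Each point of $\Sigma$
is within distance $o(\sigma)$ of $Z$. Since all radii are comparable up
to powers of $L$, errors of size $\e(\sigma)^c$ are negligible.

\subsection{The layers}
Choose $\theta=\theta_j\to0$ with $\theta\ge L^{-1/4}$ and
$\int_{B_R}|\nu'|^2d\mu\le\theta^2R^m$ for all radii in
Proposition~\ref{plane}. Define
\begin{gather*}
q=(|\nu'|^2+\theta^2\nu_n^2)^{1/2},\qquad
\beta=\min\{1,\,2\log(q/\theta)/|\log\theta|\},\\
J(x)=\int K(x-z)|\nu(x)\wedge\nu(z)|^2d\mu(z).
\end{gather*}
Thus $0\le\beta\le1$, and $\beta=1$ where $q\ge\sqrt\theta$. In contrast
to $I$, the quantity $J$ does not see parallel layers of opposite
orientation.

\begin{lemma}\label{tilt}
One has $\int_{B_R}\beta^2d\mu=o(R^m)$ and
\[
\int_{B_R}\Big(J(x)+\int K(x-z)|\beta(x)-\beta(z)|^2d\mu(z)\Big)d\mu(x)
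=o(LR^{m-2}).
\]
\end{lemma}
\begin{proof}
The first claim follows from $\beta\le2q/(\theta|\log\theta|)$. By
\eqref{kR} and \eqref{ap},
\begin{equation}\label{qq}
\iint K\,q(x)^2|\zeta_R(x)-\zeta_R(z)|^2d\mu\,d\mu\le C\theta^2LR^{m-2}.
\end{equation}
We use Lemma~\ref{SZ} with $F(\xi)=|M\xi|$,
$M=\operatorname{diag}(1,\dots,1,\theta)$. Then $w=q|\nabla u|$, and
\[
q(x)q(z)-M\nu(x)\cdot M\nu(z)\ge
\frac{|M\nu(x)\wedge M\nu(z)|^2}{2q(x)q(z)}
\ge\frac{\theta^2|\nu(x)\wedge\nu(z)|^2}{2q(x)q(z)} .
\]
From \eqref{SF} and \eqref{qq} we obtain
\begin{equation}\label{Stheta}
\iint K\,\frac{|\nu(x)\wedge\nu(z)|^2}{q(x)q(z)}\,\zeta_R(x)^2d\mu\,d\mu
\le CLR^{m-2}.
\end{equation}
We have $|q(x)-q(z)|\le C|\nu(x)\wedge\nu(z)|$ and
$|\log(a/b)|^2\le(a-b)^2/(ab)$. So \eqref{Stheta} proves the claim on
the oscillation of $\beta$. It also bounds the integral of $J$ over
$B_R\cap\{q\le\sqrt\theta\}$ by $C\sqrt\theta LR^{m-2}$. On the rest of
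$B_R$ we have $J\le\beta^2I$. By \eqref{S} with $\zeta=\beta\zeta_R$,
the claim just proved, and \eqref{qq}, the integral of $\beta^2I$ is
$o(LR^{m-2})$.
\end{proof}

Let $\calA_R=\{x'\in\R^m:R<|x'|<eR\}$.

\begin{lemma}\label{layers}
On $\{R_j/L<|x'|<L^{101}R_j\}$ there is a Lipschitz function $\chi$ with
values in $[0,1]$, and on $\{\chi>0\}$ there are smooth functions
$g_1<\dots<g_N$, with the following properties. The graphs of the $g_i$
lie in $\Sigma\cap\{\kappa>0\}$, $|g_i|<|x'|$, and $|\nabla g_i|=o(1)$
uniformly. Further, $|\nabla\chi|\le a_1+a_2$, where
\[
\int_{\calA_R}(1-\chi)=o(R^m),\qquad\int_{\calA_R}a_1^2=o(R^{m-2}),
\qquad\int_{\calA_R}a_2=\negl R^{m-1}.
\]
Outside a subset of $\calA_R$ of measure $o(R^m)$, the function
$v(x',\cdot)$ changes sign exactly $N$ times in $(-|x'|,|x'|)$.
\end{lemma}
\begin{proof}
On $\Sigma$ define
\[
\bar\beta=\frac{\varphi_{\sigma/10}*(\beta\mu)}{\varphi_{\sigma/10}*\mu},
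\qquad b=\min\{1,\,2\bar\beta+1-\kappa\}.
\]
By Lemma~\ref{tilt} there is a scale $s\in[R^{1/4},R^{1/3}]$ with
$\int_{B_{2R}}Q_s\beta\,d\mu=o(R^{m-2})$. The balls $B_{\sigma/10}(x)$,
$x\in\Sigma$, are flat. So \eqref{poinc} and Fubini's theorem give
$\int_{\Sigma\cap B_R}|\nabla\bar\beta|^2=o(R^{m-2})$. Also
$\int_{\Sigma\cap B_R}b=o(R^m)$. Where $b<1$, half of the averaged mass
has $q<\sqrt\theta$, and therefore $|\n'|\le2\sqrt\theta$.

By Lemma~\ref{density} and Proposition~\ref{plane}, the part of
$\{v=0\}$ with $|x_n|\le|x'|$ over our annulus satisfies
$|x_n|=o(|x'|)$. For each $x'$ let $b_1\le b_2\le\dots$ be the values of
$b$ at the points of this part of $\Sigma$ above $x'$, completed by
ones. Since $\Sigma\cap\{b<1\}$ is locally a graph, the $b_i$ are
Lipschitz. Almost everywhere, $\nabla b_i$ is zero or the gradient of
$b$ along one of the sheets. We set
\[
\chi=b_{N+1}-b_N .
\]
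Where $\chi>0$, the $N$ points with the smallest values of $b$ form
smooth graphs, which we order by height. The bounds on $a_1$ and $a_2$
follow from the estimate for $\nabla\bar\beta$ and from \eqref{kappa}.

Finally we rescale to $R=1$. The function $\sum_i(1-b_i)$ tends weakly to
$N$ by \eqref{ident}. Its gradient tends to zero in $L^1$, so it
converges in $L^1$. The sum of $b$ over the points above $x'$ tends to
zero in $L^1$, and the projection of $\calB$ has negligible measure. So
on most vertical lines $v$ has exactly $N$ zeros, and all of them have
$b=o(1)$. This proves the remaining claims.
\end{proof}

\subsection{The force between the layers}
Fix a dyadic $\sigma_0\in[\sigma/8,\sigma/4]$ and $\delta=10^{-3}$. Set
\[
\calN=\sum_{s>\sigma_0}K_s*u,\qquad p=(\pi I/8)^{1/2},\qquad
Z'=\{d_Z\le R_j^{1/2}\}.
\]
By \eqref{norm}, a parallel layer of opposite orientation at distance
$d$ produces $p=1/d$ and $\frac\pi2|\calN|=1/d$. We show that these
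relations survive as inequalities. Fix $\eta_0>0$ so small that, for
$x\in Z'$ and $100R_j^{1/2}\le r\le100\eta_0/p(x)$, the ball $B_r(x)$ is
flat with normal $\nu(x)$.

\begin{lemma}\label{oned}
For each $\eta>0$ there is $\eta'>0$ such that the following holds for
large $j$. Let $x\in Z'$, $\rho=1/p(x)\ge R_j^{3/4}$, and
$J(x)\le\eta'I(x)$. Then there is $h:\R\to[-1,1]$ with $h(t)=\sgn t$ for
$|t|<\rho$ and
\[
\int_{B_{\rho/\eta}(x)}|u(z)-h(\nu(x)\cdot(z-x))|\,dz\le\eta\rho^n .
\]
\end{lemma}
\begin{proof}
Consider a sequence with $J/I\to0$, and rescale so that $x=0$,
$\nu(x)=e_n$, $\rho=1$. By \eqref{mass} and Lemma~\ref{core}(ii), a
subsequence converges in $L^1_{\rm loc}$ to a $BV_{\rm loc}$ function
with values $\pm1$. Since $J\to0$, the limit is a function $h$ of $z_n$
alone. By Lemma~\ref{step} and the slab property on small scales, $h$
jumps upwards at $0$. Further,
$|\nu-e_n|^2|\nabla u|\ge4(\partial_nu)_-$. So by \eqref{norm} a downward
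jump at $t$ forces $8/(\pi t^2)\le I=8/\pi$, that is, $|t|\ge1$.
\end{proof}

\begin{lemma}\label{force}
There is $C_0$ such that $p^*=(1+\delta)p+C_0J^{1/2}$ has the following
properties for large $j$.
\begin{enumerate}
\item[(i)] On $Z'\cap B_R$ one has $\frac\pi2|\calN|\le p^*+S$, where
$\int_{Z'\cap B_R}S^2d\mu\le C(\log\Lambda)^2R^{m-2}$.
\item[(ii)] Let $z_1\ne z_2$ be points of $\Sigma$ on one vertical line.
Let $x_i\in Z'\cap B_{4\sigma}(z_i)$ with $|\nu'(x_i)|\le1/10$. Then
\[
(|z_1-z_2|+R_j/N)\max\{p^*(x_1),p^*(x_2)\}\ge1 .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
We choose $\eta$ small depending on $\delta$ and $\eta_0$, then $\eta'$
by Lemma~\ref{oned}, and then $C_0$ large.

(i) Let $\rho=1/p(x)$. If $\rho<R_j^{3/4}$, then
$\frac\pi2|\calN|\le C/\sigma\le p$. Otherwise we first consider the
scales $s>\max\{\sigma_0,\eta_0\rho\}$. Their contribution is at most
$C/(\eta_0\rho)$, which is bounded by $\frac2\pi C_0J^{1/2}$ if
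$J>\eta'I$. If $J\le\eta'I$, we replace $u$ by $h$, with an error at most
$\frac2\pi\delta/\rho$. The sum of the kernels is radial and bounded by
$K$. The function $h-\sgn$ vanishes on $(-\rho,\rho)$ and takes values
in $[-2,0]$ on the right of this interval and in $[0,2]$ on the left.
So $h$ contributes at most $2\int_\rho^\infty dt/(\pi t^2)=\frac2\pi p$.

It remains to treat the scales $\sigma_0<s\le\eta_0\rho$. Those above
$R$ contribute $C/R$. For dyadic $r$ between $CR_j^{1/2}$ and $s$, apply
Lemma~\ref{step} with the optimal $e$, and let $b_r$ be the distance of
$x$ from the resulting plane. All these balls are flat, so $b_r\le r/10$.
Comparing consecutive scales gives
$b_{2r}\le b_r+Cr(\omega_{2r}+r^{-c})$. Since $K_s$ is radial,
\[
|K_s*u(x)|\le\frac Cs\Big(\omega_s+s^{-c}+\frac{b_s}s\Big)
\le\frac C{s^2}\sum_{CR_j^{1/2}\le r\le s}r\,\omega_r^\flat(x)+CR^{-1-c}.
\]
Here $\omega_r^\flat(x)=\omega_r(x)$ if $B_{10r}(x)$ is flat, and
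$\omega_r^\flat(x)=0$ otherwise. We define $S$ as $C/R$ plus $\pi/2$
times the sum of the right-hand side over $\sigma_0<s\le R$.

By \eqref{Ibound} there is a scale $s_0\in[R^{1/4},R^{1/3}]$ with
$\int_{B_{50R}}I_{s_0}\,d\mu\le CR^{m-2}$. By \eqref{poinc}, \eqref{mass}
and Fubini's theorem,
\[
\int_{Z'\cap B_R}(\omega_r^\flat)^2d\mu\le CR^m\big((r/R)^2+R^{-1/5}\big).
\]
So each of the $O(\log\Lambda)$ terms in $S$ has norm at most
$CR^{m/2-1}$.

(ii) Suppose the inequality fails. Let $p(x_1)\ge p(x_2)$ and
$\rho=1/p(x_1)$. Then $\rho\ge R_j/N\gg\sigma$ and
$6\sigma\le|z_1-z_2|\le\rho/(1+\delta)$. If $|z_1-z_2|\le\eta_0\rho$, the
points of $Z$ closest to $z_1$ and $z_2$ violate \eqref{cone} in
$B_{\eta_0\rho}(x_1)$. Otherwise $C_0J(x_1)^{1/2}\le1/(\eta_0\rho)$, so
Lemma~\ref{oned} applies at $x_1$. It shows that $u$ is close in mean to
a constant on $B_r(x_2)$, where $r=\min\{\delta,\eta_0\}\rho/10$. But
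this ball is flat because $p(x_2)\le p(x_1)$. So $u$ is close there to a
jump passing near its centre, a contradiction.
\end{proof}

We transfer these estimates to $\Sigma$. Let $\eta_\Sigma$ be a cutoff
function, smooth at scale $\sigma$, which equals one within distance
$\sigma$ of $\Sigma$ and vanishes beyond distance $2\sigma$. For
$z\in\Sigma\cap\{\kappa>0\}$ put
\begin{gather*}
P(x,z)=\eta_\Sigma(x)\frac{\varphi_{4\sigma}(x-z)}
{\int_\Sigma\varphi_{4\sigma}(x-\cdot)},\qquad
\tilde p=\max\{p^*,\tfrac\pi2|\calN|\},\\
\bar p(z)^2=\frac12\int P(x,z)\tilde p(x)^2d\mu(x).
\end{gather*}
Then $\int_\Sigma P(x,\cdot)\le1$ and $\int P(\cdot,z)\,d\mu=2+\negl$. On
$\{\chi>0\}$ we write $p_i(x')=\bar p(x',g_i(x'))$.

\begin{proposition}\label{hardy}
Let $R\in[R_j,L^{100}R_j]$ and $\zeta=\zeta_0(\cdot/R)$ with a fixed
$\zeta_0\in C_c^\infty(\R^m\setminus\{0\})$. Then
\begin{equation}\label{H}
\sum_{i=1}^N\int_{\{\chi>0\}}\zeta^2p_i^2\,dx'\le
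(1+\delta)^2\frac{NL}4\int|\nabla\zeta|^2dx'+o(LR^{m-2}).
\end{equation}
Moreover, on $\{\chi>0\}$,
\begin{equation}\label{gap}
(g_N-g_1+R_j)\max_ip_i\ge\frac{N-1}{1+\delta}.
\end{equation}
\end{proposition}
\begin{proof}
We multiply $\zeta$ by a cutoff function in $x_n/R$ and use \eqref{S}.
The scales in $[\Lambda,R/\Lambda]$ are estimated by \eqref{dir}. The
others contribute $O(R^{m-2}L^{1/2}\log\Lambda)$ by \eqref{ap}. With
Proposition~\ref{plane} we get
\[
\int\zeta^2p^2d\mu\le\frac\pi8\cdot\frac{2L}\pi\cdot2N
\int|\nabla\zeta|^2dx'+o(LR^{m-2}).
\]
By Lemmas~\ref{tilt} and~\ref{force}(i), the same bound holds for
$\tilde p$ with the additional factor $(1+\delta)^2$. Outside $Z'$ we
use here $|\calN|\le C/\sigma$ and Lemma~\ref{core}(iii). Averaging with
$P$ gives \eqref{H}.

Let $z_i=(x',g_i(x'))$. By Chebyshev's inequality a fixed fraction of
the measure $P(\cdot,z_i)\mu$ has $\tilde p\le(1+\delta)p_i$. All but a
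negligible fraction lies in $Z'$ and has $|\nu'|\le1/10$. So we can
choose points $x_i$ with all three properties. We apply
Lemma~\ref{force}(ii) to consecutive layers and add up.
\end{proof}

\begin{proposition}\label{equation}
Let $\psi$ be Lipschitz on $\Sigma$, with $\psi=0$ outside
$B_{R/2}\cap\{\kappa>0\}$. Then
\[
\Big|\int_\Sigma\Div_\Sigma(\psi e_n)\Big|\le
\frac{2+o(1)}L\int_\Sigma|\psi|\bar p
+\frac{C\log\Lambda}L\int_\Sigma|\nabla\psi|
+\negl R^{m-1}\|\psi\|_\infty .
\]
\end{proposition}
\begin{proof}
We denote the last term by $\mathcal E$. Let
$\tilde\psi(x)=\int_\Sigma P(x,\cdot)\psi$ and $X=\tilde\psi e_n$.
Everywhere $\sigma^k|\nabla^kX|\le C\|\psi\|_\infty$ for $k\le2$. Within
distance $\sigma$ of $\Sigma$, Poincar\'e's inequality gives
\begin{equation}\label{gradX}
|\nabla X(x)|+\sigma|\nabla^2X(x)|\le
C\sigma^{-m}\int_{\Sigma\cap B_{4\sigma}(x)}|\nabla\psi| .
\end{equation}
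Consider the points within distance $5\sigma$ of $\{\psi\ne0\}$ whose
distance from $\Sigma$ exceeds $\sigma/2$. They satisfy
$d_Z\ge\sigma/4$ by the slab property. By Lemma~\ref{core}, their
contribution to all integrals of $\nabla X$ against $\mu$ or $W(u)\,dx$
is absorbed in $\mathcal E$.

We insert $X$ in the first identity of \eqref{inner}. For
$s\in[\Lambda^k,R/\Lambda^k]$ we use \eqref{var}. If the constant $k$ is
large, the errors add up to at most $\mathcal E$. The other scales
$s\le\sigma_0$ and the potential contribute at most
$C\log\Lambda\int_\Sigma|\nabla\psi|+\mathcal E$. This follows from
\eqref{crude}, \eqref{gradX} and Lemma~\ref{density}. For the large
scales,
\[
\sum_{s>\sigma_0}E_s'(0)=
\int X\cdot\nabla u\,\big(\calN-c\,u/\sigma_0\big)\,dx .
\]
The last term equals a multiple of $\sigma_0^{-1}\int(1-u^2)\Div X$,
which is at most $\mathcal E$ by Lemma~\ref{core}(ii). Altogether,
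\[
\frac L\pi\Big|\int\Div_\nu X\,d\mu\Big|\le
\int|\tilde\psi||\calN|\,d\mu
+C\log\Lambda\int_\Sigma|\nabla\psi|+\mathcal E .
\]
The first term on the right is at most
$\frac2\pi(2+o(1))\int_\Sigma|\psi|\bar p$.

By Proposition~\ref{surface}(i) and \eqref{gradX}, we can replace
$\int\Div_\nu X\,d\mu$ by $2\int_\Sigma\Div_\Sigma X$, with error
$\negl\int_\Sigma|\nabla\psi|+\mathcal E$. Finally,
\[
\Big|\int_\Sigma\Div_\Sigma((\tilde\psi-\psi)e_n)\Big|\le
C\int_\Sigma|A||\tilde\psi-\psi|\le\negl\int_\Sigma|\nabla\psi|,
\]
because $\sigma|A|$ is negligible.
\end{proof}

\section{Separation of the layers and conclusion of the proof}\label{conclusion}
\begin{proposition}\label{multone}
The multiplicity in Proposition~\ref{plane} is $N=1$.
\end{proposition}
\begin{proof}
Assume $N\ge2$. Let $D=g_N-g_1$ on $\{\chi>0\}$ and $D=0$ elsewhere, and
set $f=\log(D+R_j)$. We consider $R\in[R_j,L^{100}R_j]$, and $\zeta$ as
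in Proposition~\ref{hardy}. By \eqref{H} and \eqref{gap},
\begin{equation}\label{Dlower}
\int_{\{\chi>0\}}\zeta^2(D+R_j)^{-2}\,dx'\le CLR^{m-2}.
\end{equation}

{\bf Step 1. An inequality for $f$.}
We lift $\psi=\zeta^2\chi^2/(D+R_j)$ to the graph of $g_N$ and to the
graph of $g_1$. We apply Proposition~\ref{equation} to both functions and
subtract. On a graph,
\[
\int_\Sigma\Div_\Sigma(\psi e_n)=
\int\frac{\nabla g\cdot\nabla\psi}{\sqrt{1+|\nabla g|^2}}\,dx' .
\]
The difference of the two fluxes is $\mathbf a\nabla D$, with a matrix
$\mathbf a=\mathrm{Id}+o(1)$. Hence
\begin{multline}\label{ineq0}
\int\zeta^2\chi^2\,\mathbf a\nabla f\cdot\nabla f
-\int\mathbf a\nabla f\cdot\nabla(\zeta^2\chi^2)\\
\le\frac{2+o(1)}L\int\zeta^2\chi^2\frac{p_1+p_N}{D+R_j}
+\frac{C\log\Lambda}L\int|\nabla\psi|+o(R^{m-2}).
\end{multline}
For nonnegative numbers one has
\[
(p_1+p_N)\max_ip_i\le\frac{1+\sqrt2}2\sum_ip_i^2 ;
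\]
the worst case is the quadratic form $p_1^2+p_1p_N$. By \eqref{gap} and
\eqref{H}, the first term on the right of \eqref{ineq0} is at most
\[
(1+\delta)^3\,\frac{1+\sqrt2}2\,\frac N{2(N-1)}\int|\nabla\zeta|^2
+o(R^{m-2})\le1.22\int|\nabla\zeta|^2+o(R^{m-2}).
\]

Let $\mathcal F=R^{m-2}+\int\zeta^2\chi^2|\nabla f|^2$. Since
$|\nabla f|\le1/R_j$ on $\{\chi>0\}$, all terms containing $a_2$ are
negligible. The term on the left which contains $a_1$ is
$o(\mathcal F)$. By \eqref{Dlower} and H\"older's inequality,
$\int|\nabla\psi|\le CL^{1/2}\mathcal F$, so the second term on the
right is $o(\mathcal F)$ as well. Therefore
\begin{equation}\label{ineq}
\int\chi^2\big(\zeta^2|\nabla f|^2-\nabla f\cdot\nabla\zeta^2\big)
\le1.22\int|\nabla\zeta|^2+o(\mathcal F).
\end{equation}
In particular $\mathcal F\le CR^{m-2}$.

{\bf Step 2. Sublinear growth.}
Let $\med(R)$ be a median of $f$ on $\calA_R$. We claim that there is
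$T>0$ such that, for large $j$ and all $R\in[R_j,L^{100}R_j]$,
\begin{equation}\label{median}
\med(e^TR)\le\med(R)+0.99\,T .
\end{equation}
Take any sequence of such radii, and set $f_j(y)=f(Ry)-\med(R)$,
$\chi_j(y)=\chi(Ry)$. On compact subsets of $\R^m\setminus\{0\}$ we have
$\chi_j\to1$ in $W^{1,1}$, and $\chi_j\nabla f_j$ is bounded in $L^2$.
Let $f_j^M$ be the truncation of $f_j$ at $\pm M$. Then $\chi_jf_j^M$ is
locally bounded in $W^{1,1}$ by $C+o(1)M$, by Poincar\'e's inequality and
the normalization of the median. So a subsequence of $f_j$ converges
almost everywhere to some $f_\infty\in H^1_{\rm loc}(\R^m\setminus\{0\})$,
and $\chi_j\nabla f_j\rightharpoonup\nabla f_\infty$ in $L^2_{\rm loc}$.
From \eqref{ineq},
\begin{equation}\label{limit}
\int|\zeta\nabla f_\infty-\nabla\zeta|^2\le2.22\int|\nabla\zeta|^2
\quad\text{for all }\zeta\in C_c^\infty(\R^m\setminus\{0\}).
\end{equation}

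Let $\bar f(t)$ be the mean of $f_\infty$ on $\{|y|=e^t\}$, and
$\lambda=(m-2)/2\in[0,2]$. We choose
$\zeta=|y|^{-\lambda}\eta(\log|y|)$, where $\eta$ is a cutoff function
between $[0,T]$ and $[-1,T+1]$. By Jensen's inequality,
\[
\int_0^T(\bar f'+\lambda)^2dt\le2.22\,\lambda^2T+C .
\]
Since $\sqrt{2.22}<1.49$ and $\lambda\le2$, it follows that
\[
\bar f(T)-\bar f(0)\le0.98\,T+C\sqrt T .
\]
Inequality \eqref{limit} also gives a scale-invariant bound for
$\nabla f_\infty$ in $L^2$ on annuli. So every median of $f_\infty$ on
$\calA_{e^t}$ differs from $\bar f(t)$ by at most $C$. These constants
depend only on $m$, and limits of medians of $f_j$ are medians of
$f_\infty$. This proves \eqref{median} for $T$ large.

{\bf Step 3. Iteration.}
We have $\med(R_j)\le\log R_j+C$. Iterating \eqref{median} we reach a
radius $R\in[e^{-T}L^{100}R_j,L^{100}R_j]$ with
\[
\med(R)\le\log R_j+C+0.99\log(R/R_j)\le\log(R/L)+C .
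\]
Thus $D+R_j\le CR/L$ and $\chi>0$ on at least one third of $\calA_R$.
Then \eqref{Dlower} gives $L^2\le CL$, which is false for large $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Propositions~\ref{plane} and~\ref{multone}, the rescaled measures
$\mu$ at radius $R_j$ converge to $2\calH^m$ on $\{x_n=0\}$. A subsequence
of $u(R_j\,\cdot)$ converges in $L^1_{\rm loc}$ to a function which
equals $1$ or $-1$ on each side of this plane. By
Lemma~\ref{density} and Lemma~\ref{core}(ii), the convergence is locally
uniform away from the plane. By Lemma~\ref{layers}, $v$ changes sign
exactly once on most vertical lines, so the two values differ. After a
reflection the limit is $\sgn x_n$. Consequently
\[
R_j^{-m}\int\phi(x/R_j)\,(|\nabla u|-\partial_nu)\,dx\to0
\quad\text{for all }\phi\in C_c^\infty(\R^n).
\]
Hence $M_a(0,R_j)\to0$ for every $a\in[7/8,1)$. By Lemma~\ref{iterate},
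$\sup_xM_{a-\delta'}(x,r)\to0$ as $r\to\infty$ for every
$\delta'\in(0,1/8]$. Proposition~\ref{liouville} then gives
$\nu_n\ge a-\delta'$, $\mu$-almost everywhere. Letting $a\to1$ and
$\delta'\to0$ we obtain $\nabla u=|\nabla u|e_n$. So $u$ is a monotone
function of $x_n$.
\end{proof}

\end{document}
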